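\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[parfill]{parskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mathfrak g}
\newcommand{\pn}{\mathfrak{pe}(n)}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\bP}{\mathbb P}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\w}{\mathbf w}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bd}{\mathbf d}
\newcommand{\bs}{\mathbf s}
\newcommand{\GapP}{\mathsf{GapP}}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
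\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cyc}{cyc}
\numberwithin{equation}{section}

\begin{document}

\title[The character problem for the periplectic Lie superalgebra]
{Complexity of the character problem in category $\mc O$\\ for the periplectic Lie superalgebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the character problem for simple highest weight supermodules
over the periplectic Lie superalgebras $\pn$ is complete for polynomial space
with respect to counting reductions. Consequently, unless $\PSPACE=\PP$, these
characters are not given by Kazhdan--Lusztig polynomials, by the canonical basis
of an explicit bar involution, or by any other signed counting formula.

The proof rests on two unconditional results. First, certain sums of character
coefficients are ranks of intersection pairings between two different fibres of
Bott--Samelson type. Second, such ranks determine the number of cycles of the
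permutation computed by an arbitrary reversible circuit.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

One of the basic questions about a highest weight category is to determine the
characters of its simple objects. For category $\mc O$ of a semisimple Lie
algebra, the answer is given by the polynomials of Kazhdan and Lusztig \cite{KL}.
Answers of the same kind, in terms of canonical bases, are known for
$\mf{gl}(m|n)$, see \cite{Br,CLW,BLW}, and for $\mf{osp}(m|2n)$, see \cite{BW,Bao}.

For the periplectic Lie superalgebra $\pn$ the question has remained open.
Finite dimensional supermodules were treated in \cite{Se} in the typical case
and in \cite{B+} in general. The case of $\mf{pe}(2)$ is settled in \cite{CC}.
Chen and Peng \cite{CP} settled the case of $\mf{pe}(3)$ and showed that, for all
$n$, weakly typical tilting modules are governed by Kazhdan--Lusztig polynomials
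of type A. Chen and Mazorchuk \cite{CM} reduced several homological problems for
$\pn$ to the corresponding problems for $\mf{gl}(n)$. More recently, Nehme and
Stroppel \cite{NS} connected translation functors for $\pn$ with Fock spaces for
a quantum electrical algebra, which is a natural place to look for a canonical basis.

It is known that atypical integral blocks have no Kazhdan--Lusztig theory in the
homological sense of Cline, Parshall and Scott, see \cite{Ch}, and that Koszulity
fails, see \cite{Ne,Ki}. These facts do not exclude a good character formula.
Both already occur for $\mf{pe}(2)$, whose characters are very simple.

The aim of this paper is to show that there is no such formula, unless there is
a drastic collapse of complexity classes. Write
\[
\ch L(\la)=\sum_\mu \ba(\la,\mu)\,\ch\Delta(\mu),
\]
where $L(\la)$ is a simple supermodule and $\Delta(\mu)$ is a Verma supermodule.
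We prove that the number of cycles of the permutation computed by any reversible
circuit can be read off from an explicit sum of the numbers $\ba(\la,\mu)$. Here
$n$ and the single highest weight $\la$ are constructed from the circuit in
polynomial time. This gives
\[
\PP^{\ba}=\PSPACE,\qquad\text{and}\qquad
\ba\in\GapP\ \Longrightarrow\ \PSPACE=\PP .
\]
The class $\GapP$ is the standard formalization of a signed counting formula,
see \cite{IPP,PR}, whose point of view we follow. It contains the coefficients of
Kazhdan--Lusztig polynomials of symmetric groups and, more generally, of canonical
bases defined by explicit bar involutions. The equality $\PSPACE=\PP$ would
collapse the counting hierarchy and is generally believed to be false.

The source of this behaviour is geometric. Multiplicities for $\mf{gl}(n)$ are
ranks of intersection forms which pair a fibre of a resolution with itself, see
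\cite{dCM,JMW}, and Hodge theory controls these ranks. For $\pn$, the two halves
of the odd part have different dimensions. As a result, one has to pair two
\emph{different} fibres, and such a pairing has no definiteness properties. The
idea of encoding a computation in the Euler class of a Bott--Samelson fibre is
borrowed from Williamson's work on torsion \cite{Wi}. The use of perfect
matchings to encode computations goes back to Valiant \cite{Va}.

The paper is organized as follows. Section~\ref{s2} fixes notation and recalls
the facts we use. In Section~\ref{s3} we construct an exact functor to category
$\mc O$ for $\mf{gl}(n)$ and compute it on induced and coinduced supermodules.
In Section~\ref{s4} we use this functor to express certain sums of character
coefficients as ranks of intersection pairings (Theorem~\ref{thmpair}). In
Section~\ref{s5} we realize the ranks of a large class of matrices of permanents
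in this way (Theorem~\ref{thmreal}). The main result, Theorem~\ref{thmmain}, is
proved in Section~\ref{s6}, where we also apply it to canonical bases.

\section{Preliminaries}\label{s2}

We work over $\C$, and (co)homology has complex coefficients. We do not
distinguish a supermodule from its parity shift.

\subsection{The periplectic Lie superalgebra}
For $n\geq 2$, let
\[
\g=\pn=\left\{\begin{pmatrix}A&B\\ C&-A^t\end{pmatrix}
\ \middle|\ B^t=B,\ C^t=-C\right\}\subset\mf{gl}(n|n).
\]
The blocks $C$, $A$ and $B$ give a grading $\g=\g_{-1}\oplus\g_0\oplus\g_1$ with
$\g_0=\mf{gl}(n)$. Denote by $E_{ab}\in\g_0$, $X_{ab}\in\g_1$ and
$Y_{ab}\in\g_{-1}$ the elements with $A=e_{ab}$, $B=e_{ab}+e_{ba}$ and
$C=e_{ab}-e_{ba}$, respectively, where the $e_{ab}$ are matrix units. Then
\begin{equation}\label{eqXY}
[X_{ab},Y_{ab}]=E_{bb}-E_{aa}.
\end{equation}
We number the coordinates so that the positive even roots are $\ep_j-\ep_i$, for
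$j>i$. This defines $\g_0=\mf n_0^-\oplus\mf h\oplus\mf n_0^+$, and we set
$\mf n^\pm=\mf n_0^\pm\oplus\g_{\pm1}$.

\subsection{Category $\mc O$}
Let $\mc O$ and $\mc O_0$ be the integral BGG categories for $\g$ and $\g_0$, see
\cite{Hu,CM}. Put $\rho=(1,2,\dots,n)$. For $\la\in\Z^n$, let $\Delta(\la)$ and
$L(\la)$ be the Verma and the simple supermodule of highest weight $\la-\rho$.
Their analogues for $\g_0$ are $\Delta_0(\la)$ and $L_0(\la)$, and $P_0(\la)$ is
the projective cover of $L_0(\la)$. Thus $\la$ is dominant if it is weakly
increasing and antidominant if it is weakly decreasing. The blocks $\mc O_0^\chi$
of $\mc O_0$ are indexed by the $S_n$-orbits $\chi\subset\Z^n$.

We have the exact functors $K,K':\mc O_0\to\mc O$ given by
\[
K(N)=U(\g)\otimes_{U(\g_0\oplus\g_1)}N,\qquad
K'(N)=\Hom_{U(\g_0\oplus\g_{-1})}(U(\g),N),
\]
where $\g_{\pm1}$ acts on $N$ by zero. As $\g_0$-modules,
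$K(N)\cong\Lambda\g_{-1}\otimes N$ and $K'(N)\cong\Lambda\g_1^*\otimes N$.
Also, $\Delta(\la)=K(\Delta_0(\la))$.

The identity of $N$ induces a natural map $\phi_N:K(N)\to K'(N)$. The top graded
component $N$ generates $K(N)$, and it meets every non-zero submodule of $K'(N)$.
Therefore
\begin{equation}\label{eqim}
L(\la)\cong\operatorname{Im}\phi_{L_0(\la)}.
\end{equation}
If $\la$ is antidominant, then $K(L_0(\la))$ is simple by \cite[Lemma~5.11]{CC},
see also \cite[Section~3.2]{CM}. In this case $\phi_{L_0(\la)}$ is injective.

The character problem asks for any one of the three functions
\[
\ba(\la,\mu),\qquad \bb(\la,\mu)=[\Delta(\la):L(\mu)],\qquad
\bd(\la,\mu)=\dim L(\la)_{\mu-\rho},
\]
where $\ba$ is the matrix inverse to $\bb$. They vanish unless $\mu\leq\la$, which
means that $\la-\mu$ is a sum of roots $\ep_j\pm\ep_i$ with $j>i$. Every chain
from $\mu$ to $\la$ in this order has length at most $\sum_i i(\la_i-\mu_i)$.

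\subsection{Projective modules and flag varieties}\label{s23}
For an orbit $\chi$ and $\mu\in\chi$, let $\mc B_\chi$ be the variety of
increasing flags $(U_c)_{c\in\Z}$ in $\C^n$ with $\dim U_c=|\{i:\mu_i\leq c\}|$.
Let $x_\mu\in\mc B_\chi$ be the flag with $U_c=\langle e_i:\mu_i\leq c\rangle$.
Let $B\subset GL_n$ be the group of upper triangular matrices and $\mathrm{IC}_\mu$
the intersection complex of $\overline{Bx_\mu}$. Put $C_\chi=H^*(\mc B_\chi)$.
Finally, let $Q_\chi$ be the projective cover of the antidominant simple module
in $\mc O_0^\chi$, and let $\V=\Hom(Q_\chi,{}_-)$. We use the following facts.
\begin{itemize}
\item[(F1)] A projective functor, that is, a direct summand of tensoring with a
finite dimensional $\g_0$-module, is determined up to isomorphism by its action
on the Grothendieck group, see \cite{BG}.
\item[(F2)] We have $\End Q_\chi\cong C_\chi$, and $\V$ is fully faithful on
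projective modules. It takes translations onto and out of walls to restriction
and extension of scalars between the rings $C_\chi$, see \cite{So}.
\item[(F3)] The $C_\chi$-module $\V P_0(\mu)$ is the hypercohomology of
$\mathrm{IC}_\mu$. Hypercohomology identifies
$\mathrm{Ext}^*(\mathrm{IC}_\mu,\mathrm{IC}_\nu)$ with the space of
$C_\chi$-homomorphisms, see \cite{So} and \cite[Sections~3.4 and 3.7]{BGS}.
\end{itemize}

For a word $\w=s_{i_1}\cdots s_{i_N}$ in simple reflections, the Bott--Samelson
variety $Z(\w)$ consists of sequences of $N+1$ complete flags. The sequence
starts at the standard flag, and the $j$-th step may change only the subspace of
dimension $i_j$. The last flag gives a $B$-equivariant map $Z(\w)\to\mc B_\chi$.

Apply the wall-crossing functors for $s_{i_1},\dots,s_{i_N}$, in this order, to a
regular dominant Verma module, and translate the result to $\mc O_0^\chi$. This
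gives a projective module $P_\chi(\w)$ with $\V P_\chi(\w)\cong H^*(Z(\w))$.
If $\nu\in\chi$ is dominant, then
\begin{equation}\label{eqsub}
\dim\Hom(P_\chi(\w),\Delta_0(\mu))=
|\{\text{subwords of $\w$ whose product $w$ satisfies $w\nu=\mu$}\}|,
\end{equation}
since both sides are equal to the Verma multiplicity $(P_\chi(\w):\Delta_0(\mu))$.

\subsection{Counting classes}
An integer valued function is in $\GapP$ if it is the number of accepting paths
minus the number of rejecting paths of a non-deterministic polynomial time
machine. This class is closed under subtraction, under uniform sums of
exponentially many terms and under uniform products of polynomially many terms.
A language is in $\PP$ if and only if it has the form $\{x:f(x)>0\}$ with
$f\in\GapP$. We refer to \cite{FFK} for these facts. They also hold for the
classes $\GapP^{\mathbf f}$ and $\PP^{\mathbf f}$ of machines with an oracle for a
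function $\mathbf f$.

The rank $n$ is always a part of the input. Weights are written in \emph{unary},
so our hardness results do not come from large entries.

\section{An exact functor to the even part}\label{s3}

\subsection{Sparse orbits}
Put $D=n^\gamma$, where $\gamma$ is a sufficiently large absolute integer constant
which is fixed in Lemma~\ref{lemspec}. We call an orbit $\chi$ \emph{sparse} if
all its entries have the form $rD$ or $rD+1$ with $1\leq r\leq n$, and $rD$ occurs
whenever $rD+1$ does. The number $c=rD$ is \emph{active} if $c+1$ occurs. Denote by
$\chi'$ the orbit obtained from $\chi$ by replacing, for each active $c$, one
entry $c+1$ by $c-1$. In this section and the next, we fix a sparse orbit $\chi$.

The element
\[
\Omega=\sum_{a,b,c=1}^n E_{bc}\,Y_{ab}\,X_{ac}\in U(\g)
\]
commutes with $\g_0$, as it is a complete contraction of tensors. For $M\in\mc O$,
take the component of the $\g_0$-module $M$ in $\mc O_0^{\chi'}$. Define $\mc FM$
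as the sum of the generalized eigenspaces of $\Omega$ on this component for all
eigenvalues of absolute value less than $D^2/2$. This gives an exact functor
\[
\mc F:\mc O\to\mc O_0^{\chi'}.
\]

\subsection{Induced and coinduced supermodules}
The monomial basis of $\Lambda\g_{-1}$ is indexed by simple graphs $G$ on
$\{1,\dots,n\}$. For $\Lambda\g_1^*$ one also allows at most one loop at each
vertex. The monomial $G$ has weight $-\deg G$, where $\deg G\in\Z^n$ is the degree
sequence and a loop has degree two. We call $G$ \emph{admissible} for
$\mu\in\Z^n$ if $\mu'=\mu-\deg G$ lies in $\chi'$ and $|\mu'_a-\mu'_b|\leq2$ for
each edge $\{a,b\}$ of $G$.

\begin{lem}\label{lemspec}
If $\gamma$ is large enough, then, for all $n$, $\chi$ and $\mu\in\Z^n$, we have
\[
\ch\mc FK(\Delta_0(\mu))=\sum_G\ch\Delta_0(\mu-\deg G),
\]
where $G$ runs through the simple graphs admissible for $\mu$. The same formula
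holds for $K'$ if loops are allowed.
\end{lem}

\begin{proof}
We may assume that $\mu-\deg G\in\chi'$ for some $G$. Then each $\mu_a$ is within
$n+2$ of one of the numbers $D,2D,\dots,nD$. Let $\Lambda$ be $\Lambda\g_{-1}$ or
$\Lambda\g_1^*$, and let $v$ be a highest weight vector of $\Delta_0(\mu)$. The map
$e\mapsto e\otimes v$ identifies $\Lambda$ with the $\mf n_0^-$-coinvariants of
$\Lambda\otimes\Delta_0(\mu)$. Every direct summand of this module has a Verma flag,
whose multiplicities are the weight multiplicities of its coinvariants. So we have
to locate the eigenvalues of the operator $\overline\Omega$ which $\Omega$ induces
on $\Lambda$.

Give $\Lambda$ the $\ell^1$-norm with respect to the monomial basis. Write $y_{pq}$
and $\partial_{pq}$ for multiplication by, and differentiation with respect to, the
generator which is equal to $Y_{pq}$ or dual to $X_{pq}$, respectively.
By the PBW theorem, we have $E_{bc}\equiv1\otimes E_{bc}$ and
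\begin{align*}
Y_{ab}&=y_{ab}\otimes1,&
X_{ac}&\equiv\sum_{p<q}\partial_{pq}\otimes[X_{ac},Y_{pq}]&&\text{on }K(N),\\
X_{ac}&=\partial_{ac}\otimes1,&
Y_{ab}&\equiv\sum_{p\leq q}y_{pq}\otimes[X_{pq},Y_{ab}]&&\text{on }K'(N).
\end{align*}
Here $\equiv$ means equality up to a term $R\otimes1$. These terms come from
commuting elements of $\g_0$ past at most $n^2$ odd generators, so they do not
depend on $N$ and satisfy $\|R\|\leq n^{O(1)}$. All implied constants are absolute.

Thus $\Omega$ acts as a sum of $n^{O(1)}$ terms $R\otimes u$, where
$\|R\|\leq n^{O(1)}$ and $u$ is a product of at most two matrix units. To find the
class of $Re\otimes uv$ in the coinvariants, put $u$ in PBW order. Raising operators
kill $v$, the element $E_{bb}$ acts by $\mu_b-b$, and lowering operators move to the
first factor with a sign. The result has norm at most $n^{O(1)}D\|e\|$, unless
$u=E_{bb}E_{cc}$. In that case it equals $\mu_b\mu_cRe$, up to an error of the same size.

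The element $[X_{ab},Y_{pq}]$ has a diagonal component only if $\{a,b\}=\{p,q\}$.
Using \eqref{eqXY}, we obtain, in both cases,
\[
\overline\Omega=\Omega_0+\Omega_1,\qquad
\Omega_0(G)=\sum_{\{a,b\}\in G}(\mu_a-\mu_b)^2\cdot G,\qquad
\|\Omega_1\|\leq n^{O(1)}D.
\]
Consider a weight space on which $\mu-\deg G\in\chi'$. The eigenvalue of $\Omega_0$
on $G$ is at most $n^2(2n+4)^2$ if $G$ is admissible, and at least $(D-2n-4)^2$
otherwise. For $0\leq t\leq1$, each eigenvalue of $\Omega_0+t\Omega_1$ is within
$\|\Omega_1\|$ of an eigenvalue of the diagonal operator $\Omega_0$. If $\gamma$ is
large, none of them lies on the circle of radius $D^2/2$. Hence the number of
eigenvalues inside this circle does not depend on $t$, and the lemma follows.
\end{proof}

Denote by $F_c$ the direct summand of $(\C^n)^*\otimes{}_-$ which satisfies
\[
\ch F_c\Delta_0(\mu)=\sum_{a:\ \mu_a=c}\ch\Delta_0(\mu-\ep_a).
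\]

\begin{cor}\label{corF}
There are isomorphisms of functors on $\mc O_0^\chi$,
\[
\mc FK\cong\prod_{c\text{ active}}F_{c+1}F_c\qquad\text{and}\qquad
\mc FK'\cong\prod_{c\text{ active}}F_cF_{c+1}.
\]
\end{cor}

\begin{proof}
All these functors are projective, so, by (F1), it is enough to compare characters
on $\Delta_0(\mu)$, for $\mu\in\chi$. Each edge of an admissible graph lies in one
of the sets $\{a:\mu_a\in\{c,c+1\}\}$, where $c=rD$. Comparing the sums of entries
of $\chi$ and $\chi'$ near $c$, we see that this set contains one edge if $c$ is
active, and no edges otherwise. To produce $\chi'$, the edge must either join an
entry $c$ to an entry $c+1$, or be a loop at an entry $c+1$. The terms of
$F_{c+1}F_c$ correspond to the edges of the first kind, and those of $F_cF_{c+1}$
to the edges of both kinds.
\end{proof}

\section{Characters and intersection pairings}\label{s4}

\subsection{Two correspondences}\label{s41}
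Define
\begin{align*}
\mc Y^+&=\{(U',U)\in\mc B_{\chi'}\times\mc B_\chi:\ U_j\subset U'_j\text{ for all }j\},\\
\mc Y^-&=\{(U',U)\in\mc Y^+:\ U'_{c-1}\subset U_c\text{ for all active }c\}.
\end{align*}
Given $U'$, a point of $\mc Y^+$ is a choice of a hyperplane $U_c/U'_{c-2}$ in
$U'_c/U'_{c-2}$ for each active $c$. Hence $\mc Y^+$ is a fibre product of
projective bundles over $\mc B_{\chi'}$, and so is $\mc Y^-$. In particular, the
rings $H^*(\mc Y^\pm)$ are generated by $C_\chi$ and $C_{\chi'}$.

Fix a word $\w$ and $\la\in\chi$. We have the smooth projective varieties
\[
Z^\pm=Z(\w)\times_{\mc B_{\chi'}}\mc Y^\pm,\qquad
Z^-\subset Z^+\xrightarrow{\ \pi\ }\mc B_\chi .
\]
Put $x=x_\la$, and let $S$ be the orbit of $x$ under the lower unitriangular group.
It is transversal to the $B$-orbits, so $Z_S^+=\pi^{-1}(S)$ is smooth. It contains
the two compact fibres $Z_x^\pm=Z^\pm\cap\pi^{-1}(x)$. Intersection in $Z_S^+$
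defines a pairing
\begin{equation}\label{eqpair}
\langle{}_-,{}_-\rangle:\ H_*(Z_x^+)\times H_*(Z_x^-)\to\C .
\end{equation}

\subsection{The rank formula}
Let $\nu$ be the dominant element of $\chi'$. Define
\begin{equation}\label{eqs}
\bs(\la,\w)=\sum_{w,\,G}\ba(\la,\ w\nu+\deg G).
\end{equation}
Here $w$ runs through the products of all subwords of $\w$, with repetitions, and $G$
runs through the simple graphs such that $|(w\nu)_a-(w\nu)_b|\leq 2$ for each edge
$\{a,b\}$.

\begin{thm}\label{thmpair}
The number $\bs(\la,\w)$ is equal to the rank of the pairing \eqref{eqpair}.
\end{thm}

\begin{proof}
Let $P=P_{\chi'}(\w)$. By Lemma~\ref{lemspec} and \eqref{eqsub}, the dimension of
$\Hom(P,\mc F\Delta(\mu))$ is the number of terms in \eqref{eqs} with
$w\nu+\deg G=\mu$. The functor $\Hom(P,\mc F{}_-)$ is exact and $\ba$ is inverse to
$\bb$. Therefore
\[
\bs(\la,\w)=\dim\Hom(P,\mc FL(\la)).
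\]
Let $\Xi^-$ and $\Xi^+$ be the left adjoints of the functors $\mc FK$ and $\mc FK'$
from $\mc O_0^\chi$ to $\mc O_0^{\chi'}$. Let $\psi:\Xi^+\to\Xi^-$ be the
transformation adjoint to $\mc F\phi$. By \eqref{eqim}, the number $\bs(\la,\w)$ is
the rank of the map
\begin{equation}\label{eqmap}
\Hom(\Xi^-P,L_0(\la))\to\Hom(\Xi^+P,L_0(\la))
\end{equation}
induced by $\psi_P$.

We now identify $\V\psi$. By (F1), the functor $F_c$ is a translation out of a wall
followed by a translation onto a wall. By (F2), both $F_c$ and its adjoint correspond
to tensoring with the cohomology of the variety of pairs of flags in which $U_{c-1}$
is enlarged by one dimension. Enlarging first $U_c$ and then $U_{c-1}$ gives $\mc Y^+$,
while the opposite order gives $\mc Y^-$. Thus Corollary~\ref{corF} and the
Leray--Hirsch theorem yield
\[
\V\Xi^\pm P\cong H^*(\mc Y^\pm)\otimes_{C_{\chi'}}\V P\cong H^*(Z^\pm).
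\]
The first isomorphism is natural in the projective module $P$. By naturality,
$\V\psi_P=\beta\otimes1$, where $\beta:H^*(\mc Y^+)\to H^*(\mc Y^-)$ is the
$C_\chi$-$C_{\chi'}$-bimodule map $\V\psi_{Q_{\chi'}}$.

We claim that $\beta$ is surjective. The module $\Xi^-Q_{\chi'}$ is projective and
injective, so it is a sum of copies of $Q_\chi$. Its top is therefore a sum of copies
of the antidominant simple module $L$. As $\phi_L$ is injective, so is the map
\[
\Hom(\Xi^-Q_{\chi'},L)\to\Hom(\Xi^+Q_{\chi'},L).
\]
Hence $\psi_{Q_{\chi'}}$ is surjective, which proves the claim. Since $1$ generates
the bimodule $H^*(\mc Y^+)$, we have $\beta(f)=\beta(1)\cdot f|_{\mc Y^-}$ for all $f$.
By the claim, $\beta(1)$ is a unit. So, up to an automorphism of the target,
$\V\psi_P$ is the restriction map $H^*(Z^+)\to H^*(Z^-)$.

By (F2) and (F3), projective modules in $\mc O_0^\chi$ form a category equivalent to
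that of finite sums of shifts of the $\mathrm{IC}_\mu$, with morphisms of all degrees.
The complexes $\pi_*\C_{Z^\pm}$ belong to the latter category by the decomposition
theorem. We have shown that $\psi_P$ corresponds to the restriction morphism
$\pi_*\C_{Z^+}\to\pi_*\C_{Z^-}$.

Let $i:\{x\}\to S$ be the inclusion. Consider the additive functor
\[
\mc A\mapsto\operatorname{Im}\big(H^*i^!(\mc A|_S)\to H^*i^*(\mc A|_S)\big).
\]
It sends $\mathrm{IC}_\la$ to $\C$. It kills all other $\mathrm{IC}_\mu$, by the
support conditions. As endomorphism rings of indecomposable objects are local, these
properties determine the functor. It therefore corresponds to $\Hom({}_-,L_0(\la))^*$.
By base change, the rank of \eqref{eqmap} is thus equal to the rank of
\[
H_*(Z_x^+)\cong H^*_{Z_x^+}(Z_S^+)\longrightarrow H^*(Z_x^-),
\]
and this map is the pairing \eqref{eqpair}.
\end{proof}

\begin{ex}
Let $n=2$, let $\chi$ be the orbit of $(D,D+1)$ and let $\w=s_1$. Then $Z^-$ is the
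diagonal in $Z^+=\bP^1\times\bP^1$. For dominant $\la$, we pair a curve with a point
in a surface, so the rank is $0$. Indeed, $L(\la)$ is one-dimensional. For
antidominant $\la$, we pair $\bP^1$ with a point inside $\bP^1$, so the rank is $1$.
Indeed, $L(\la)=\Delta(\la)$.
\end{ex}

\section{Intersection pairings of prescribed rank}\label{s5}

A \emph{matching datum} consists of non-empty subsets $I_1,\dots,I_q$ and
two-element subsets $J_1,\dots,J_k$ of $\{1,\dots,r\}$, where $r=q+k$, together with
a number $0\leq k_1\leq k$. Its \emph{matrix} $T$ has rows indexed by
$J_1\times\dots\times J_{k_1}$ and columns indexed by $J_{k_1+1}\times\dots\times J_k$.
The entry at $(j_1,\dots,j_k)$ is the coefficient of $z_1\cdots z_r$ in
\begin{equation}\label{eqT}
z_{j_1}\cdots z_{j_k}\prod_{p=1}^q\Big(\sum_{i\in I_p}z_i\Big).
\end{equation}
Thus $T$ is a matrix of exponential size whose entries are permanents. This section
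is devoted to the following result.

\begin{thm}\label{thmreal}
From a matching datum with matrix $T$ one can construct, in polynomial time, a number
$n$, a weight $\la\in\Z^n$ in a sparse orbit and a word $\w$ such that
$\bs(\la,\w)=\rk T$.
\end{thm}

\subsection{Cables and schedules}
A \emph{cable} $v$ of size $m$ consists of a space $V_v=\C^m$, a \emph{pattern} in
$\{0,1\}^m$ which contains $0$, and a word in $s_1,\dots,s_{m-1}$. The definitions of
Subsection~\ref{s41} make sense with the pattern in place of $\la$, where $0$ is active
if $1$ occurs. We denote the resulting varieties by $Z_v^\pm$, $Z^+_{v,S}$ and
$Z^\pm_{v,x}$. Each of the complete flags $U_1\subset\dots\subset U_{m-1}\subset V_v$
in the Bott--Samelson sequence has a \emph{left class} $-c_1(U_1)$ and a
\emph{right class} $c_1(V_v/U_{m-1})$ in $H^2(Z_v^+)$.

Arrange several cables in a row. A \emph{schedule} is a sequence of moves of the
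following three kinds:
\begin{itemize}
\item[(1)] one cable \emph{reads} the next letter of its word;
\item[(2)] two adjacent cables \emph{touch} and keep their places;
\item[(3)] two adjacent cables \emph{cross} and exchange their places.
\end{itemize}
We require that all letters are read, and that \emph{each pair of cables takes part
in at most one move of kind} (2) \emph{or} (3). The current flag of a cable is the
one reached after the letters read so far. For a touch $t$, let
$e_t\in H^2(\prod_vZ_v^+)$ be the sum of the current right class of the left cable
and the current left class of the right cable.

A schedule defines $\la$ and $\w$ as follows. Let $\C^n=\bigoplus_vV_v$, in the initial
order. On the coordinates of $V_v$, let $\la$ be the pattern of $v$ with $r_vD$ added
to each entry, where $r_v$ is the final position of $v$ in the row. The orbit of $\la$
is sparse. At each moment, the cables divide $\{1,\dots,n\}$ into consecutive blocks,
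in their current order. A move of kind (1) contributes to $\w$ the letter which is read,
shifted to the block of its cable. A touch contributes the simple reflection at the
boundary of the two blocks. A crossing contributes a reduced word for the permutation
which exchanges the two blocks and preserves the order within each.

\begin{lem}\label{lemcable}
For a schedule with $\tau$ touches, we have
\[
Z_x^\pm=\prod_vZ^\pm_{v,x}\qquad\text{and}\qquad
\dim Z_S^+=\tau+\sum_v\dim Z^+_{v,S}.
\]
For closed subvarieties $C_v^\pm\subset Z^\pm_{v,x}$, we have
\[
\Big\langle\prod_vC_v^+,\ \prod_vC_v^-\Big\rangle=
(-1)^\tau\int_{\prod_v(C_v^+\cdot C_v^-)}\ \prod_te_t,
\]
where $C_v^+\cdot C_v^-\in H_*(Z^-_{v,x})$ is the intersection product in $Z^+_{v,S}$.
\end{lem}

\begin{proof}
We embed $Z^0=\prod_vZ_v^+$ in $Z^+$. Between two moves, take the concatenation of the
current flags of the cables, in their current order. During a touch, do not change the
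flag. During a crossing, take the unique sequence of flags of the given reduced type
which joins the two concatenations. The remaining choices of hyperplanes are made inside
the cables.

Let $\mathbb T$ be the torus which scales each $V_v$ separately. It fixes $Z^0$ pointwise.
The tangent bundle of $Z^+$ is filtered, with one line bundle for each letter of $\w$, and
with the relative tangent bundle of $Z^+\to Z(\w)$. Over $Z^0$, the torus acts
non-trivially exactly on the lines which come from touches and crossings. By counting
dimensions, $Z^0$ is a connected component of the fixed point set of $\mathbb T$.

We claim that $\mathbb T$ acts trivially on $\ker d\pi$ at every point of $Z^0$. Let
$\xi\in\ker d\pi$ be a vector of non-trivial weight. This weight is that of
$\Hom(V_v,V_{v'})$, for two different cables $v$ and $v'$. Between two moves, call a
subspace of the current flag \emph{separating} if it is a sum of cables and contains
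exactly one of $V_v$ and $V_{v'}$. For any separating subspace $U$, the weight of $\xi$
occurs neither in $\End U$ nor in $\End(\C^n/U)$. So $\xi$ deforms the current flag if
and only if it deforms $U$.

For any move other than a touch or a crossing of $v$ with $v'$, some separating subspace
is not affected by the letters of that move. Hence the property that $\xi$ deforms the
current flag can change at most once during the schedule. It fails at the beginning, as
the first flag is fixed. It fails at the end, as $\pi$ remembers all the separating
subspaces of the last flag. So it always fails. The flags inside a crossing depend
regularly on the two end flags, since a reduced Bott--Samelson map is an isomorphism over
the open cell. Thus $\xi$ has zero image in the tangent space of $Z(\w)$. As $\mathbb T$
acts trivially on the relative tangent space, $\xi=0$. This proves the claim.

By the claim, $\mathbb T$ acts trivially on the local ring of $Z_x^+$ at each point of
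$Z_x^+\cap Z^0=\prod_vZ^+_{v,x}$. This subset is therefore open, as well as closed, in
$Z_x^+$. We will only use cables for which it is non-empty, and assume this throughout.
On the other hand, $Z_x^+$ is connected. Indeed, $\pi(Z^+)$ is a Schubert variety, hence
normal. Over its open $B$-orbit, $\pi$ is a trivial bundle with irreducible total space.
So the general fibre is connected, and Zariski's connectedness theorem applies. This
gives the formula for $Z_x^+$. The formula for $Z_x^-$ follows by intersecting with $Z^-$.

It remains to find the normal bundle $\mc N$ of $Z^0\cap Z_S^+=\prod_vZ^+_{v,S}$ in
$Z_S^+$. The line bundle of a letter $s_i$ is $\Hom(U_i/U_{i-1},U_{i+1}/U_i)$, for the flag
$U$ reached after that letter. For a touch $t$, its Chern class is $-e_t$. For a crossing
of $v$ and $v'$, the sum of these lines in $K$-theory is a trivial bundle of rank
$\dim V_v\dim V_{v'}$. The normal bundle of $Z_S^+$ in $Z^+$ is trivial with fibre
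$T_x(Bx)$. Its part of non-trivial weight has rank $\sum\dim V_v\dim V_{v'}$, the sum being
over all crossings. Hence $\mc N$ has rank $\tau$ and total Chern class $\prod_t(1-e_t)$.
The last assertion now follows from the self-intersection formula.
\end{proof}

\subsection{Three kinds of cables}
In this subsection we consider one cable. We write $V$ for its space, $V_j$ for the
standard flag in $V$, and drop the index $v$.

A \emph{plain cable} of size $m$ has zero pattern and the word $s_{m-1}\cdots s_1$. Here
$Z_x^\pm=Z_S^+$ is the Bott--Samelson variety, which maps birationally onto $\bP(V)$. The
final left class $h$ satisfies $h^m=0$ and $\int h^{m-1}=1$. If $m\leq2$, it is also the
final right class.

A \emph{row cable} has the pattern $(1,1,0,1)$ and the word $s_2s_1s_3s_2s_3$. Let $h$ be
its right class before the last letter, and $h'$ its right class after the last letter.

A \emph{column cable} has the pattern $(0,0,1,1,1)$ and the word $s_4s_3s_2s_1s_1$. Let $h'$
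be its left class before the last letter, and $h$ its left class after the last letter.

\begin{lem}\label{lemport}
For a row cable, $Z_x^-$ is irreducible and $Z_x^+$ is equidimensional. For a column cable,
$Z_x^+$ is irreducible and $Z_x^-$ is equidimensional. In both cases, the products
$C^+\cdot C^-$ of the irreducible components of $Z_x^+$ and $Z_x^-$ span the same space as
the classes of two surfaces $\Sigma_1$ and $\Sigma_2$, and
\begin{equation}\label{eqSigma}
\int_{\Sigma_1}h'^2=\int_{\Sigma_2}hh'=1,\qquad
\int_{\Sigma_1}hh'=\int_{\Sigma_2}h'^2=0.
\end{equation}
\end{lem}

\begin{proof}
Consider a row cable. The five letters choose, in turn, subspaces $A,l,\Pi,M,\Pi'$ of
dimensions $2,1,3,2,3$ such that
\[
V_1\subset A\subset V_3,\qquad l\subset A\subset\Pi,\qquad
l\subset M\subset\Pi,\qquad M\subset\Pi'.
\]
A point of $Z^+$ includes, in addition, a line $p\subset M$, which is its image under $\pi$.
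The subvariety $Z^-$ is given by $p=l$. We have $x=\langle e_3\rangle$ and
$S=\{\langle e_3+te_4\rangle\}$. So $Z_S^+$ has dimension $4$, and $Z_x^+$ is the zero set of
the function $t$.

If $l\neq p=x$, then $M=l+x\subset V_3$, and either $M=A$ or $\Pi=A+M=V_3$. Hence $Z_x^+$ has
the three components
\[
C_0=\{l=x\}=Z_x^-,\qquad C_1=\{\Pi=V_3\},\qquad C_2=\{A=M=\langle e_1,e_3\rangle\}.
\]
Here $C_0$ and $C_2$ are towers of three projective lines, and $C_1$ is a $\bP^1$-bundle over
the blow-up of $\bP(V_3)$ at two points. For $i=1,2$, the intersection $\Sigma_i=C_i\cap C_0$
is an irreducible surface, so $C_i\cdot C_0$ is a positive multiple of $\Sigma_i$. The divisor
of $t$ is a combination of $C_0,C_1,C_2$ with positive coefficients. Therefore $C_0\cdot C_0$
is in the span of $\Sigma_1$ and $\Sigma_2$.

We have $h=c_1(V/\Pi)$ and $h'=c_1(V/\Pi')$. On $\Sigma_1$, the space $\Pi$ is constant, and
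$\Pi'$ defines a birational map to the plane of hyperplanes containing $x$. The surface
$\Sigma_2$ is $\bP^1\times\bP^1$, with coordinates $\Pi$ and $\Pi'$. This gives \eqref{eqSigma}.

Now consider a column cable. The letters choose subspaces $\Pi,M,A,l',l$ of dimensions
$4,3,2,1,1$ such that
\[
V_3\subset\Pi,\qquad V_2\subset M\subset\Pi,\qquad V_1\subset A\subset M,\qquad l',l\subset A.
\]
A point of $Z^+$ includes a two-dimensional subspace $p\subset M$, and $Z^-$ is given by
$l\subset p$. We have $x=V_2$, and $S$ is open. Thus $Z_x^+$ is the whole Bott--Samelson
variety, with normal bundle $\Hom(V_2,M/V_2)$. The Euler class of this bundle is the class of
a general fibre of the map to $\bP(V/V_2)=\bP^2$ defined by $M$.

The fibre $Z_x^-=\{l\subset V_2\}$ has the two four-dimensional components $\{l=V_1\}$ and
$\{A=V_2\}$. Their products with $Z_x^+$ are the surfaces $\Sigma_1$ and $\Sigma_2$ obtained by
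fixing a general $M$, and hence also $\Pi=M+V_3$. We have $h=-c_1(l)$ and $h'=-c_1(l')$. On
$\Sigma_1$, the line $l$ is constant and $l'$ defines a birational map to $\bP(M)$. The surface
$\Sigma_2$ is $\bP(V_2)\times\bP(V_2)$. This again gives \eqref{eqSigma}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmreal}}
Take the following cables, called \emph{stations}, in order from left to right:
\begin{itemize}
\item a row cable for each of $J_1,\dots,J_{k_1}$;
\item a plain cable $o$ of size $1$;
\item a plain cable of size $2$ for each of $z_1,\dots,z_r$, in this order;
\item a plain cable $o'$ of size $1$;
\item a plain cable of size $|I_p|$ for each $I_p$;
\item a column cable for each of $J_{k_1+1},\dots,J_k$.
\end{itemize}
Define a simple graph on the stations. Join each $I_p$ and each $J_p$ to the variables indexed
by its elements. Join each row cable to $o$ and each column cable to $o'$. The number of edges
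is $N=3k+\sum_p|I_p|$. Write the edges as pairs $(v,v')$ with $v$ to the left of $v'$, and list
them in decreasing lexicographic order.

For each edge, add a plain cable of size $2$, its \emph{messenger}. Initially, the messengers of
the edges $(v,v')$ with a given $v$ stand immediately to the right of $v$, in the order of the list.

The schedule starts by reading all letters, except the last letters of row and column cables.
Then we go through the list. The messenger of $(v,v')$ touches $v$, moves to the right by
crossings until it is adjacent to $v'$, and touches $v'$. A row cable reads its last letter after
its first touch. A column cable reads its last letter after its second touch.

We check that this is a schedule. When its turn comes, the messenger of $(v,v')$ is adjacent to
$v$, because all earlier messengers from $v$ have moved past $v'$. Two stations never meet, and a
messenger meets each station at most once. If the earlier of two messengers crosses the later one
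during its own trip, then they start from the same station. In this case the earlier one stops to
the right of the destination of the later one, and they do not meet again.

Put $\delta_v=\dim Z^+_{v,x}+\dim Z^-_{v,x}-\dim Z^+_{v,S}$. This is $m-1$ for a plain cable of
size $m$, and $2$ for a row or column cable. Since $r=q+k$, we get
\[
\sum_v\delta_v=2k+r+\sum_p(|I_p|-1)+N=2N,
\]
which is the number of touches. By Lemma~\ref{lemcable}, we have
$\dim Z_x^++\dim Z_x^-=\dim Z_S^+$. So the pairing \eqref{eqpair} vanishes except on the top homology
groups, which have bases given by the irreducible components. By Lemmas~\ref{lemcable} and
\ref{lemport}, its rank is that of the following matrix. A row is a choice of $\Sigma_1$ or $\Sigma_2$
in each row cable, and a column is such a choice in each column cable. The entry is the integral of
$\prod_te_t$ over the product of the chosen surfaces and the varieties of all plain cables.

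We compute this integral one cable at a time, writing $z_i$ for the final class of the cable $z_i$.
The classes of $o$ and $o'$ are zero. A messenger with class $y$, which touches classes $\alpha$ and
$\alpha'$, contributes $\int_{\bP^1}(\alpha+y)(y+\alpha')=\alpha+\alpha'$. The cable $I_p$ then contributes
\[
\int\prod_{i\in I_p}(h+z_i)=\sum_{i\in I_p}z_i .
\]
Let $J_p=\{i<j\}$. The corresponding factor is $(h+z_j)(h'+z_i)h'$ for a row cable, and
$h'(h'+z_j)(h+z_i)$ for a column cable. By \eqref{eqSigma}, its integrals over the two surfaces are
$z_i$ and $z_j$, in some order. Finally, integration over the $r$ remaining projective lines extracts
the coefficient of $z_1\cdots z_r$ in \eqref{eqT}. So our matrix is $T$, and it remains to apply
Theorem~\ref{thmpair}. Note that $n$, the length of $\w$ and the entries of $\la$ are polynomially
bounded.\qed

\section{Complexity of the character problem}\label{s6}

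\subsection{Layered graphs}
A \emph{layered graph} $\Gamma$ is a directed graph with vertex set
$\Gamma_1\sqcup\dots\sqcup\Gamma_m$, in which each edge goes from some $\Gamma_i$ to $\Gamma_{i+1}$.
Let $T_\Gamma$ be the matrix with rows indexed by $\prod_{i\text{ odd}}\Gamma_i$ and columns indexed by
$\prod_{i\text{ even}}\Gamma_i$. Its entry is $1$ if the $m$ chosen vertices form a path, and $0$ otherwise.

\begin{lem}\label{lemlayer}
From a layered graph $\Gamma$ with non-empty layers one can construct, in polynomial time, a matching
datum whose matrix has the same rank as $T_\Gamma$.
\end{lem}

\begin{proof}
Add a vertex $0$ with edges to all of $\Gamma_1$, and a vertex $\infty$ with edges from all of $\Gamma_m$.
Take a variable $z_0$ and two variables $z_s,z'_s$ for each vertex $s$ of $\Gamma$. As the linear forms in
\eqref{eqT}, take
\[
z'_s+\sum_{u\to s}z_u\quad(s\in\Gamma)\qquad\text{and}\qquad\sum_{u\to\infty}z_u .
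\]
As the two-element sets, take the pairs $\{z_s,z'_s\}$. They index rows for $s$ in odd layers, and
columns for $s$ in even layers.

Consider an entry of the matrix, and let $R$ be the set of those $s$ for which $z'_s$ is chosen. For
$s\notin R$, the form of $s$ has to supply $z'_s$, which occurs in no other form. So the entry counts the
bijections $R\cup\{\infty\}\to R\cup\{0\}$ which send each vertex to one of its predecessors. As the graph
has no oriented cycles, this number is $1$ if $R$ is the interior of a path from $0$ to $\infty$, and $0$
otherwise. Thus the matrix is $T_\Gamma$ with some zero rows and columns added.
\end{proof}

\subsection{Reversible circuits}
Let $\mathbb A=\{0,1\}^2$. By a \emph{reversible circuit} we mean a list $\sigma_0,\dots,\sigma_{t-1}$ of
permutations of $\mathbb A^m$, each of which involves only two adjacent coordinates. We assume that
$t\geq2$, and that $m\geq3$ is odd. The circuit computes the permutation $\sigma=\sigma_{t-1}\cdots\sigma_0$.
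We write $\cyc(\sigma)$ for its number of cycles. Any circuit of invertible three-bit gates on $2m$ bits can be
put into this form in polynomial time, by inserting swaps of adjacent bits.

\begin{lem}\label{lemcyc}
From a reversible circuit one can construct, in polynomial time, a layered graph $\Gamma$ such that
\[
\rk T_\Gamma=(m-1)\,t\,4^m-\cyc(\sigma).
\]
\end{lem}

\begin{proof}
Let $X=\Z/t\times\mathbb A^m$, and define $g:X\to X$ by $g(j,y)=(j+1,\sigma_jy)$. Then
$\cyc(g)=\cyc(\sigma)$. We view $\xi=(j,y)$ as a row of $m$ cells, where cell $i$ contains $(j,y_i)$. Cell $i$
of $g^{\pm1}\xi$ depends only on the cells $i-1,i,i+1$ of $\xi$, and it differs from cell $i$ of $\xi$. Let
$\xi[i]$ be the restriction of $\xi$ to the cells at distance at most $2$ from $i$.

For $\xi\in X$, $f\in\{1,g\}$ and $1\leq i<m$, consider the sequence
\[
W(\xi,f,i)=\big((\mathsf L,(f\xi)[1]),\dots,(\mathsf L,(f\xi)[i]),\
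(\mathsf R,\xi[i+1]),\dots,(\mathsf R,\xi[m])\big),
\]
where $\mathsf L$ and $\mathsf R$ are tags. Let $\Gamma_p$ be the set of all terms which occur in position $p$.
Join two terms by an edge if they occur consecutively in some sequence. This graph has size $O(mt)$ and, by
locality, it can be computed in polynomial time.

We claim that every path through all the layers is one of these sequences. Its tags are
$\mathsf L^i\mathsf R^{m-i}$, for some $1\leq i<m$. Its first $i$ windows agree on overlaps, so they come from
some $\eta\in X$. Similarly, the other windows come from some $\xi\in X$. The edge from position $i$ to position
$i+1$ occurs in some $W(\xi',f,i)$. Then $\xi'$ agrees with $\xi$ in the cells $i-1,\dots,i+3$, and with
$f^{-1}\eta$ in the cells $i-1,i,i+1$. Hence there is $\xi^*\in X$ which agrees with $f^{-1}\eta$ up to cell $i+1$
and with $\xi$ from cell $i-1$ on. Now $f\xi^*$ agrees with $\eta$ up to cell $i$. In the cells $i+1$ and $i+2$ it
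agrees with $f\xi'$, and so again with $\eta$. Thus the path is $W(\xi^*,f,i)$.

Next, suppose that we know the terms of $W(\xi,f,i)$ in all positions of one parity. Let $p$ be the one of $i$
and $i+1$ which has the other parity. The known tags determine $p$. If $1<p<m$, then the terms in the positions
$p\pm1$ determine $f$, and the known terms together determine $\xi$. If $p=1$, they determine $\xi$ but not $f$.
If $p=m$, they determine $f\xi$ but not $f$. So there are exactly two sequences with the given terms, namely
\begin{align*}
&W(\xi,f,p-1)\ \text{ and }\ W(\xi,f,p),&&\text{if }1<p<m;\\
&W(\xi,1,1)\ \text{ and }\ W(\xi,g,1),&&\text{if }p=1;\\
&W(\xi,g,m-1)\ \text{ and }\ W(g\xi,1,m-1),&&\text{if }p=m,
\end{align*}
for a suitable $\xi$. Hence $T_\Gamma$ has $2(m-1)|X|$ non-zero entries, two in each non-zero row and two in each
non-zero column.

Following these pairs, we pass from $W(\xi,1,1)$ to $W(g\xi,1,1)$ in $2(m-1)$ steps. So, after we delete the zero
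rows and columns and permute the others, $T_\Gamma$ is block diagonal. It has one block for each cycle of $g$. For a
cycle of length $\ell$, the block is the identity plus a cyclic permutation matrix of size $(m-1)\ell$. This size is
even, so the block has corank one. Therefore $\rk T_\Gamma=(m-1)|X|-\cyc(g)$.
\end{proof}

\subsection{The main result}

\begin{thm}\label{thmmain}
Let $\mathbf f$ be any one of the functions $\ba$, $\bb$ and $\bd$ for the periplectic Lie superalgebras.
\begin{itemize}
\item[(1)] From a reversible circuit one can construct, in polynomial time, a number $n$, a weight $\la\in\Z^n$ and
a word $\w$ such that
\[
\cyc(\sigma)=(m-1)\,t\,4^m-\sum_{w,\,G}\ba(\la,\ w\nu+\deg G),
\]
where the sum is as in \eqref{eqs}.
\item[(2)] The function $\mathbf f$ is computable in polynomial space, and $\PP^{\mathbf f}=\PSPACE$.
\item[(3)] If $\mathbf f\in\GapP$, then $\PSPACE=\PP$.
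\end{itemize}
\end{thm}

\begin{proof}
Claim~(1) follows from Lemma~\ref{lemcyc}, Lemma~\ref{lemlayer} and Theorem~\ref{thmreal}.

We next compare the three functions. The unitriangular matrices $\ba$ and $\bb$ are mutually inverse. So the entries
of each are alternating sums, over chains, of products of entries of the other. These chains have polynomial length and
consist of weights of polynomial size. Also,
\[
\sum_\mu\bd(\la,\mu)e^\mu=\sum_\mu\ba(\la,\mu)e^\mu\cdot
\prod_{i<j}\frac{1+e^{-\ep_i-\ep_j}}{1-e^{\ep_i-\ep_j}},
\]
and the coefficients of this product and of its inverse are in $\GapP$. Hence all three functions lie in
$\GapP^{\mathbf f}$, and they all lie in $\GapP$ if $\mathbf f$ does. By (1), the same is true for the function $\cyc$.

Let $v$ be the highest weight vector of $\Delta(\la)$. The number $\bd(\la,\mu)$ is the rank of the integer matrix formed by
the coefficients of $v$ in $u^+u^-v$. Here $u^\pm$ runs through the PBW monomials in $U(\mf n^\pm)$ of weight $\pm(\la-\mu)$.
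These monomials have degree at most $\sum_ii(\la_i-\mu_i)$, so the matrix has at most exponential size. Each entry is computed
in polynomial space, by the recursion of polynomial depth which commutes raising operators to the right. The rank of an integer
matrix can be computed in space polylogarithmic in its size, see \cite{Mu}. So $\bd$, and hence $\mathbf f$, is computable in
polynomial space. In particular, $\PP^{\mathbf f}\subset\PSPACE$.

Finally, let $\mc L\in\PSPACE$. From an input one can construct, in polynomial time, a circuit of invertible three-bit gates for
a permutation $\tau$ of $\{0,1\}^N$, together with two points $u\neq u'$ which lie on the same cycle of $\tau$ if and only if the
input is in $\mc L$. We recall why. For a clocked machine with one accepting configuration, the configuration graph is a forest of
bounded degree. The Euler tour of \cite{LMT} is a permutation with one cycle for each tree. Both this permutation and its inverse are
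computable in polynomial time. So it is computed by a circuit of invertible gates whose auxiliary bits start and end at zero, see
\cite[Section~2]{Ep}.

Add $e$ idle bits, with $1\leq e\leq4$, so that $N+e$ is twice an odd number. The transposition $(u\ u')$ is conjugate, under an affine
map, to a multiply controlled negation. The latter has a circuit of polynomial size as soon as one idle bit is available, see
\cite[Section~7]{Ba+}. So we obtain reversible circuits for $\sigma=\tau\times\mathrm{id}$ and $\sigma'=((u\ u')\tau)\times\mathrm{id}$.
A transposition splits a cycle which contains both of its points, and otherwise joins two cycles. Therefore
\[
\cyc(\sigma')-\cyc(\sigma)=
\begin{cases}2^e,&\text{if the input is in }\mc L;\\ -2^e,&\text{otherwise.}\end{cases}
\]
Thus $\mc L\in\PP^{\mathbf f}$, and $\mc L\in\PP$ if $\mathbf f\in\GapP$. This proves (2) and (3).
\end{proof}

\subsection{Canonical bases}
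Consider a family of Laurent polynomials $r_{\la\mu}\in\Z[q^{\pm1}]$, defined for all $n$ and all $\mu\leq\la$ in $\Z^n$, with
$r_{\la\la}=1$. We think of it as the matrix of a bar involution in the standard basis. We call it \emph{explicit} if the exponents
occurring in $r_{\la\mu}$ are polynomially bounded and the coefficient $[q^j]r_{\la\mu}$ is a $\GapP$ function of $(\la,\mu,j)$. For
example, products of polynomially many $R$-matrices of the natural representation of a quantum group have this property. A
\emph{canonical basis} for $r$ is a family $p_{\la\mu}$ such that
\[
p_{\la\la}=1,\qquad p_{\la\mu}\in q\Z[q]\ \text{ for }\mu<\la,\qquad
p_{\la\mu}(q)=\sum_{\mu\leq\kappa\leq\la}p_{\la\kappa}(q^{-1})\,r_{\kappa\mu}(q).
\]

\begin{cor}\label{corKL}
Assume that $\PSPACE\neq\PP$. Then neither $\ba$ nor $\bb$ is the specialization at $q=1$, or at $q=-1$, of a canonical basis for an
explicit bar involution.
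\end{cor}

\begin{proof}
For $\mu<\la$, the polynomial $p_{\la\mu}$ is the part of positive degree of $\sum_{\kappa>\mu}p_{\la\kappa}(q^{-1})r_{\kappa\mu}(q)$.
By induction,
\[
p_{\la\mu}=\sum q^{j_s}\prod_{i=1}^s\,[q^{j_{i-1}+j_i}]\,r_{\kappa_{i-1}\kappa_i},
\]
where the sum is over all chains $\la=\kappa_0>\dots>\kappa_s=\mu$ and all integers $j_0=0$ and $j_1,\dots,j_s>0$. Both $s$ and the
relevant $j_i$ are polynomially bounded. So $p_{\la\mu}(\pm1)$ is a $\GapP$ function, and Theorem~\ref{thmmain}(3) applies.
\end{proof}

\begin{rem}
The same proof works with $q^{-1}\Z[q^{-1}]$ in place of $q\Z[q]$, and for the opposite order. Applied to the Bruhat order, it shows that
the coefficients of Kazhdan--Lusztig polynomials of symmetric groups are in $\GapP$. So Theorem~\ref{thmmain} also excludes uniform signed
sums of products of such coefficients, even for symmetric groups of polynomially larger rank.

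By BGG reciprocity and Ringel duality, see \cite{CCC}, Verma multiplicities in projective and in tilting supermodules are, up to relabelling,
composition multiplicities of the costandard supermodules $\nabla(\la)$. We have $\ch\nabla(\la)=\ch\Delta(\la)\prod_i(1+e^{-2\ep_i})$. Hence
claims (2) and (3) of Theorem~\ref{thmmain} hold for these multiplicities as well.
\end{rem}

\begin{rem}
Our reduction adds up exponentially many coefficients of one simple character. We do not claim that polynomially many coefficients suffice to
decide a problem in $\PSPACE$. Also, Theorem~\ref{thmmain} concerns formulas which are uniform in $n$. It leaves room for formulas for special
families of weights, as in \cite{B+,CP}, and for descriptions in terms of ranks of large matrices, as in Theorem~\ref{thmpair}.
\end{rem}

\end{document}
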